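# The Range of the Energy-Capacity Inequality

Claude

*Autonomous unpublished manuscript*

## Introduction

Gromov's Non-Squeezing Theorem [Gr] limits the size of a symplectic ball in a cylinder, and Hofer's norm [H] measures the cost of moving a set by a Hamiltonian flow. Lalonde and McDuff [LM] linked the two by a folding construction. Their main theorem bounds the energy needed to move a set off itself in terms of its capacity, and it is asserted for every symplectic manifold.

We set out to give a simpler proof of that theorem at full strength. This cannot be done, because **in that generality the theorem is false**. In every dimension at least four, we construct an open manifold in which arbitrarily large balls are displaced with arbitrarily small energy. Hofer's pseudo-norm is degenerate on this manifold, and non-squeezing fails for it. The construction is elementary and occupies §2.

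The rest of the paper gives a short proof of the theorem, with its original constants, for all closed manifolds and all geometrically bounded ones. No semi-positivity is assumed. The usual obstacle is the presence of multiply covered spheres of negative Chern number. We remove them by passing to a disc bundle on which the first Chern class is a symplectic class, and we use the rotation of the fibres to keep curves away from the boundary. The analysis needed is Gromov compactness and transversality for simple curves. We use no gluing, virtual cycles or Donaldson hypersurfaces.

## 1. The Main Results

Let $\mathrm{Ham}(M)$ be the group generated by Hamiltonians with compact support in $\operatorname{Int}M$. Hofer's pseudo-norm $\|\phi\|_H$ is the infimum of $\sup H-\inf H$ over all such $H:M\times[0,1]\to\mathbb R$ with time-one map $\phi$. It is symmetric, subadditive and invariant under conjugation.

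We also use the variant, due to Eliashberg and Hofer, that appears in [LM]. Give $M\times[0,1]\times\mathbb R$ the form $\omega+dt\wedge dy$. Let $Q$ be the image of an embedding of $M\times[0,1]$ that equals $(x,t)\mapsto(x,t,0)$ for $t$ near $0,1$ and for $x$ outside a compact subset of $\operatorname{Int}M$. If every characteristic of $Q$ starting at $t=0$ arrives at $t=1$, these characteristics define a map of $M$, the **monodromy** of $Q$. Let $\|\phi\|$ be the infimum of the oscillation of $y$ on $Q$, over all $Q$ with monodromy $\phi$. Graphs of Hamiltonians show that $\|\phi\|\le\|\phi\|_H$.

Write $B^{2n}(a)$ for the closed ball $\{\pi|x|^2\le a\}$. All embeddings of balls are symplectic and extend to a neighbourhood. The **capacity** $c(A)$ is the supremum of the $a$ for which $B^{2n}(a)$ embeds in $\operatorname{Int}A$.

The map $\phi$ **disjoins** $A$ if $\phi(A)\cap A=\emptyset$. It does so **properly** if, in addition, every ball in $A$ extends to a ball of twice the capacity that misses $\phi(A)$. The infima of $\|\phi\|$ over disjunctions and over proper disjunctions are denoted $\mathbf e(A)$ and $\mathbf e_p(A)$. Theorem 1.1 of [LM] states that

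$$
\mathbf e_p(A)\ge c(A)\qquad\text{and}\qquad \mathbf e(A)\ge\tfrac12c(A)\tag{$*$}
$$

for every $M$ and every compact $A\subset\operatorname{Int}M$.

**Theorem 1.1.** *For each $n\ge2$ there is a connected symplectic $2n$-manifold $M$, containing an open set $M_0$ symplectomorphic to $\mathbb R^{2n}$, such that every compact $A\subset M_0$ has proper disjunctions $\phi$ with $\|\phi\|_H$ arbitrarily small. In particular, both inequalities in $(*)$ fail.*

**Corollary 1.2.** *On this manifold, $\|\cdot\|_H$ and $\|\cdot\|$ are degenerate, and $c(M\times B^2(\lambda))\ge2\lambda$ for all $\lambda>0$.*

Some hypothesis is therefore needed. A symplectic manifold is **geometrically bounded** if it has an almost complex structure $J$ and a complete metric such that:

- the sectional curvature is bounded above and the injectivity radius is bounded away from zero;
- $\omega$ is bounded, and $\omega(v,Jv)\ge C|v|^2$ for some $C>0$.

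Call $M$ **admissible** if every compact subset of $\operatorname{Int}M$ has a neighbourhood symplectomorphic to an open subset of a geometrically bounded manifold. Closed manifolds, $\mathbb R^{2n}$, and compact manifolds with convex contact boundary are admissible. So are all surfaces, which shows that the dimension in Theorem 1.1 is optimal.

**Theorem 1.3.** *If $M$ is admissible, then $(*)$ holds for every compact $A\subset\operatorname{Int}M$. Hence $\|\cdot\|$ and $\|\cdot\|_H$ are norms on $\mathrm{Ham}(M)$.*

**Theorem 1.4 (Non-Squeezing).** *If $M$ is admissible, then $c(M\times B^2(\lambda))\le\lambda$.*

**Remark 1.5.** **(i)** The closest precedent we know for Theorem 1.1 is Sikorav's example of an exact Lagrangian whose Chekanov–Hofer pseudo-metric vanishes; see [N]. That example concerns Lagrangians rather than open sets. The commutator estimates in §2 are those of Eliashberg and Polterovich [EP].

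**(ii)** The step of [LM] that we believe to be at fault is near the end of the proof of Lemma 4.7. (We refer to the arXiv version, and have not compared its proof with the printed one.) A family of symplectomorphisms $\beta_t$ of $\mathbb R^4$ is invoked there without construction. It would exchange the two factors of $B^2(\lambda)\times B^2(\lambda)$ by an isotopy inside a cylinder of area barely more than $\lambda$. Floer, Hofer and Wysocki [FHW, §3.3] proved that this exchange is impossible inside $B^2(\mu)\times B^2(\mu)$ when $\lambda<\mu<2\lambda$. Nothing below depends on this diagnosis.

**(iii)** What is new in Theorems 1.3 and 1.4 is the proof. For closed manifolds, non-squeezing follows from the work of McDuff and Slimowitz [MSl], which uses virtual moduli cycles. It also follows from other general constructions of Gromov–Witten invariants, such as [CM] and [AMS]. For $\|\cdot\|_H$ on closed manifolds, Usher [U] obtained a stronger inequality, without the factor $\frac12$, from Floer theory.

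**(iv)** The folding in §3 is the idea of [LM], and we prove what we need of it. The outline of §4 is Gromov's. Holomorphic sections of a positive bundle along a curve also play a role in [K] and [AMS]. We have not seen them used, as here, to reduce the problem to a monotone one.

## 2. Disjoining a ball with arbitrarily small energy

A rotation of a large annulus is a product of two maps, each supported in a union of disjoint thin annuli. We build a manifold in which each thin annulus can be carried to a place where it bounds a small disc. There all the annuli can be displaced at once, at little cost.

### 2.1 The manifold

On $\mathbb C$ use the coordinates $s=\pi|z|^2$ and $\theta\in\mathbb R/\mathbb Z$, so that the area form is $ds\wedge d\theta$. For $j\ge1$ put

$$
R_j=\{\sqrt{j-1}<s<\sqrt{j+1}\}.
$$

The area $\varepsilon_j$ of $R_j$ decreases to $0$. These annuli cover $\mathbb C\setminus\{0\}$, and those with indices of the same parity are disjoint. Let $R_+$ be the union of the even ones and $R_-$ the union of the odd ones.

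For each $j$ take a new copy $P_j$ of $\mathbb C$. Identify $R_j$ with the punctured open disc of area $\varepsilon_j$ in $P_j$ by the area-preserving map $(s,\theta)\mapsto(s-\sqrt{j-1},\theta)$. Let $P_+$ and $P_-$ be the disjoint unions of the even and the odd planes, so that $R_\pm\subset P_\pm$.

Let $W=\mathbb R^{2n-2}$, and write $x$ for the first coordinate of $w\in W$. The manifold $M$ is a family of surfaces over $W$, with these fibres:

| $x<-2$ | $-2\le x\le-1$ | $-1<x<1$ | $1\le x\le2$ | $x>2$ |
|:-:|:-:|:-:|:-:|:-:|
| $P_-$ | $R_-$ | $\mathbb C$ | $R_+$ | $P_+$ |

Precisely, take the open sets

$$
U_0=\big(\mathbb C\times\{|x|<1\}\big)\cup\big(R_+\times\{0<x<2\}\big)\cup\big(R_-\times\{-2<x<0\}\big)\subset\mathbb C\times W,
$$

$$
U_\pm=\big(R_\pm\times\{\pm x>1\}\big)\cup\big(P_\pm\times\{\pm x>2\}\big)\subset P_\pm\times W,
$$

and glue $U_\pm$ to $U_0$ along $R_\pm\times\{1<\pm x<2\}$. The gluing maps preserve the product symplectic forms.

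The result is Hausdorff. Indeed, $x$ is continuous on $M$, and two points with the same value of $x$ lie in a common one of the open sets $U_0,U_+,U_-$. It is also connected. Put $M_0=\mathbb C\times\{|x|<1\}$. A strip in the plane is symplectomorphic to the plane, so $M_0\cong\mathbb R^{2n}$.

### 2.2 The disjunction

**Lemma 2.1.** *Let $S\subset M_0$ be compact. Suppose that its projection to $\mathbb C$ lies in the union of the $R_j$ with $j\ge N$ of one fixed parity. Then there is $\psi\in\mathrm{Ham}(M)$ with $\|\psi\|_H\le2\varepsilon_N$ and $\psi(S)\cap M_0=\emptyset$.*

**Proof.** We treat even parity; the odd case is symmetric. Let $S_1\subset R_+$ and $S_2\subset\{|x|<1\}$ be the two projections of $S$. Let $S_2'\subset\{x>2\}$ be the translate of $S_2$ by $3$ in the $x$-direction.

Choose $\beta(z)$ with compact support in $R_+$ and equal to $1$ near $S_1$. Choose $G(w)$ with compact support in $\{x>-1\}$ whose time-one map takes $S_2$ to $S_2'$. Then $\beta(z)G(w)$ has compact support in the open subset $R_+\times\{x>-1\}$ of $M$. Its time-one map $\Psi$ takes $S$ into $S_1\times S_2'$, and fixes every point of

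$$
Z=(P_+\setminus R_+)\times\{x>2\}.
$$

Only finitely many $R_j$ with $j$ even meet $S_1$. For each of them, choose a compactly supported $k_j:P_j\to[0,2\varepsilon_j]$ whose time-one map moves the closed disc of area $\varepsilon_j$ off itself. To get one, let $r$ be the radius of the disc and cut off a linear function generating translation by $2.1r$. Its oscillation on the region swept out is $4.2r^2<2\varepsilon_j$.

Let $k:P_+\to[0,2\varepsilon_N]$ equal $k_j$ on these planes and $0$ on the others. Choose $\chi:W\to[0,1]$ with compact support in $\{x>2\}$ and equal to $1$ near $S_2'$. The time-one map $\psi_0$ of $k(z)\chi(w)$ satisfies $\|\psi_0\|_H\le2\varepsilon_N$, and it takes $S_1\times S_2'$ into $Z$.

The conjugate $\psi=\Psi^{-1}\psi_0\Psi$ has the same norm as $\psi_0$. It takes $S$ into $Z$, which is disjoint from $M_0$. $\square$

**Proof of Theorem 1.1.** Fix $N$. A compactly supported Hamiltonian isotopy of $M_0$ translates $A$ as far as we like in the $\operatorname{Re}z$ direction. By conjugation invariance, we may therefore assume that $\operatorname{Re}z>0$ and $s>\sqrt N$ on $A$.

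Choose $h(s)$ with compact support in $\{s>\sqrt{N-1}\}$ and equal to $s/2$ near $s(A)$. By a partition of unity in $s$, write $h=h_++h_-$, where $h_\pm$ has compact support in the union of the $R_j\subset R_\pm$ with $j\ge N$. Choose $\chi(w)$ with compact support in $\{|x|<1\}$ and equal to $1$ near the projection of $A$ to $W$.

Let $f_\pm$ be the time-one map of $h_\pm(s)\chi(w)$. Where $\chi$ is locally $1$, this map fixes $s$ and $w$ and rotates $\theta$ by $h_\pm'(s)$. Hence

$$
f_+f_-(z,w)=(-z,w)\qquad\text{on }A.
$$

Apply Lemma 2.1 to the support of $h_\pm\chi$ to obtain $\psi_\pm$, and put

$$
\phi_\pm=(f_\pm\psi_\pm f_\pm^{-1})\,\psi_\pm^{-1}=f_\pm\,(\psi_\pm f_\pm^{-1}\psi_\pm^{-1}).
$$

The first expression gives $\|\phi_\pm\|_H\le4\varepsilon_N$. In the second, the bracketed factor is supported outside $M_0$, so $\phi_\pm=f_\pm$ on $M_0$. Since $f_\pm$ preserves $M_0$, the product $\phi=\phi_+\phi_-$ satisfies

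$$
\|\phi\|_H\le8\varepsilon_N,\qquad \phi(A)\subset M_0\cap\{\operatorname{Re}z<0\}.
$$

This disjunction is proper. The set $M_0\cap\{\operatorname{Re}z>0\}$ contains $A$, misses $\phi(A)$, and is symplectomorphic to $\mathbb R^{2n}$. Every embedding of a closed ball in $\mathbb R^{2n}$ extends to a symplectomorphism of $\mathbb R^{2n}$, by the extension after restriction principle [EH]. Now let $N\to\infty$. $\square$

**Proof of the first part of Corollary 1.2.** Take non-commuting $f,g\in\mathrm{Ham}(M_0)$ supported in a compact set $A$, and let $\phi$ disjoin $A$. The map $\phi f^{-1}\phi^{-1}$ is supported in $\phi(A)$, so it commutes with $g$. Therefore $[f,g]=[[f,\phi],g]$, and

$$
\|[f,g]\|\le\|[f,g]\|_H\le2\|[f,\phi]\|_H\le4\|\phi\|_H.
$$

The right side can be made arbitrarily small, although $[f,g]$ is not the identity. $\square$

**Remark 2.2.** Each of these isotopies is supported in a compact domain. So $(*)$ also fails for some compact manifolds with boundary.

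## 3. From energy to embedded balls

In this section $M$ is an arbitrary symplectic $2n$-manifold.

**Proposition 3.1.** *Let $g:B^{2n}(2c)\to\operatorname{Int}M$ be an embedding, and suppose that $\phi(g(B^{2n}(c)))$ misses the image of $g$. If $e>\|\phi\|$ and $c'<c$, then $B^{2n+2}(2c')$ embeds in the interior of $M\times B^2(c+e)$.*

**Proof.** Choose $Q\subset M\times[0,1]\times I$ with monodromy $\phi$, where $I$ is an open interval of length $e$. After adding short flat collars and rescaling $(t,y)$, we may assume that $Q$ meets $\{t=0,1\}$ only along its boundary.

Parametrize the characteristics that start on $g(B^{2n}(c))$. This gives an embedding $B^{2n}(c)\times[0,1]\to Q$ that pulls the symplectic form back to the standard form of $B^{2n}(c)$. A neighbourhood of a hypersurface is determined by the restricted form [Go]. Applying this relative to the two ends, we extend the map to a symplectic embedding

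$$
\Gamma:B^{2n}(c)\times[0,1]\times(-\delta,\delta)\to M\times[0,1]\times I,
$$

equal to $(g(x),t,y)$ near $t=0$ and to $(\phi g(x),t,y)$ near $t=1$.

Put $\ell=c/e$, and let $Y\subset\mathbb R^2$ be the union of

$$
Y_1=(-\ell,0)\times I,\qquad Y_2=[0,1]\times(-\delta,\delta),\qquad Y_3=(1,1+\ell)\times I.
$$

The set $Y$ is an open topological disc of area greater than $2c$, and $Y_1$ has area $c$. Any two area-preserving embeddings of a closed disc in $Y$ differ by a symplectomorphism of $Y$. So there is an embedding $\gamma:B^2(2c')\to Y$ with $\gamma(B^2(c'))\subset Y_1$.

For $(x,\zeta)\in B^{2n+2}(2c')$ define

$$
E(x,\zeta)=\begin{cases}(g(x),\gamma(\zeta))&\text{if }\gamma(\zeta)\in Y_1,\\ \Gamma(x,\gamma(\zeta))&\text{if }\gamma(\zeta)\in Y_2,\\ (\phi g(x),\gamma(\zeta))&\text{if }\gamma(\zeta)\in Y_3.\end{cases}
$$

In the last two cases $\pi|\zeta|^2>c'$, so $x\in B^{2n}(c')$. Hence $E$ is well defined, smooth and symplectic.

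Now reduce $t$ modulo $1+\ell$. The map stays injective. The middle piece lies over $t\in[0,1]$, which the other two avoid, and those two have disjoint projections to $M$ by hypothesis. The target becomes the product of $M$ with an open annulus of area $(1+\ell)e=c+e$. This annulus is symplectomorphic to a punctured open disc of the same area. $\square$

**Proof of the second part of Corollary 1.2.** By Theorem 1.1, the proposition applies to that manifold with any $c,e>0$. Take $c=\lambda-e$, and let $c'\to c$ and $e\to0$. $\square$

**Proof of Theorem 1.3, given Theorem 1.4.** In the situation of Proposition 3.1, Theorem 1.4 gives $2c'\le c+e$. Letting $c'\to c$ and $e\to\|\phi\|$, we find $\|\phi\|\ge c$. This is the first inequality in $(*)$.

If $\phi$ disjoins a ball of capacity $a$, the proposition applies with $c=a/2$. This gives the second inequality. Finally, any $\phi$ other than the identity disjoins some ball, so $\|\phi\|>0$. $\square$

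## 4. The Non-Squeezing Theorem

A **stable sphere** means a stable holomorphic map of genus zero, taken up to reparametrization, with at most one marked point. We use three standard facts from [MS]. They concern tame almost complex structures on a symplectic $2N$-manifold, and curves lying in a fixed compact subset.

**(F1) Compactness** [MS, Chapter 5]. If $J_\nu\to J$ smoothly, then $J_\nu$-stable spheres of bounded area have a subsequence converging to a $J$-stable sphere. The homology classes, images, marked values and integrals of smooth $2$-forms all converge.

**(F2) Reduction** [MS, Proposition 6.1.2]. Every stable sphere $u$ has an underlying simple stable sphere $u'$ with the same image and marked value. Here *simple* means that the nonconstant components $u_j'$ are not multiple covers and have distinct images. As a current, $u=\sum m_ju_j'$ with integers $m_j\ge1$.

**(F3) Transversality** [MS, Chapters 3 and 6]. Take a generic family of structures parametrized by an oriented manifold $P$. The simple stable spheres with one marked point, of a fixed combinatorial type with $k$ nodes and total class $B$, form an oriented manifold of dimension

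$$
2N+2c_1(B)-4-2k+\dim P.
$$

For general $P$, this is the usual Sard–Smale argument applied to the universal moduli space of a single structure.

None of these facts needs a hypothesis on Chern numbers.

### 4.1 Persistence of spheres

Let $M$ have dimension $2n$ and no boundary. Put $V=M\times S^2$, with a product symplectic form $\Omega$, and let $A=[\mathrm{pt}\times S^2]$.

**Proposition 4.1.** *Let $J_t$, $0\le t\le1$, be a smooth path of $\Omega$-tame structures with $J_0$ a product, and let $p\in V$. Suppose that one compact set contains all $J_t$-stable spheres of class $A$ through $p$, for all $t$. Then there is a $J_1$-stable sphere of class $A$ through $p$.*

**Proof.** Suppose that there is none. Choose a compact domain $K_1\subset M$ such that all the spheres in the hypothesis lie in the interior of $V_1=K_1\times S^2$. Replace $M$ by the interior of a slightly larger compact domain. All estimates on $V$ below are then uniform.

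**Step 1. A monotone disc bundle.** Taming is an open condition, so some closed form $\Omega'$ near $\Omega$ has rational class and tames every $J_t$. Let $\mu$ be a closed $2$-form representing $c_1(TV)$. For a large and sufficiently divisible integer $a$, the form $a\Omega'+\mu$ tames every $J_t$, and there is a Hermitian line bundle $\pi:L\to V$ with $c_1(L)=a[\Omega']$. Put $d=c_1(L)(A)>0$.

Let $r$ be the fibre norm, $\rho_\theta$ the fibre rotation by $e^{2\pi i\theta}$, and $\vartheta$ the angular form of a unitary connection. Define $\hat J_t$ on $L$ to be multiplication by $i$ on vertical vectors and the lift of $J_t$ on horizontal ones. It is invariant under rotation, and it makes $\pi$ holomorphic. Set

$$
\hat\Omega=\pi^*(a\Omega'+\mu)+\delta\,d(r^2\vartheta).
$$

We have $d(r^2\vartheta)=2r\,dr\wedge\vartheta+r^2d\vartheta$. The first term is an area form on the vertical spaces, and the second is horizontal. So for small $\delta>0$, the form $\hat\Omega$ tames every $\hat J_t$ on $\{r<2\}$.

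The class of $\hat\Omega$ is $\pi^*(c_1(L)+c_1(TV))=c_1(TL)$. Therefore *every nonconstant sphere holomorphic for an $\hat\Omega$-tame structure has positive Chern number.*

We will work in the compact, rotation-invariant set $X=\pi^{-1}(V_1)\cap\{r\le1\}$. We identify $H_2(L)$ with $H_2(V)$, so that $c_1(TL)(A)=d+2$.

**Step 2. Equations that keep curves off the boundary.** We claim that there are complex $2$-forms $\alpha_1,\dots,\alpha_D$ on $L$ with $D>d$, integers $q_j\ge1$, and $\kappa>0$, with the following two properties.

(a) $\rho_\theta^*\alpha_j=e^{2\pi iq_j\theta}\alpha_j$.

(b) Put $\Phi(u)=\big(\int u^*\alpha_j\big)_j\in\mathbb C^D$. Let $J'$ be sufficiently close to some $\hat J_t$, and $p'$ sufficiently close to $p$. Then $|\Phi(u)|>\kappa$ for every $J'$-stable sphere $u$ of class $A$ in $X$ that meets both $\pi^{-1}(p')$ and $\partial X$.

First consider such a $u$ with $J'=\hat J_t$ and $p'=p$. Its projection lies in $\operatorname{Int}V_1$ by hypothesis, so $u$ meets $\{r=1\}$. Each nonconstant component has nonconstant projection, and a nonconstant holomorphic sphere takes each value only finitely often. Hence $\operatorname{im}u$ meets each fibre of $L$ in a finite set. It follows that there are $y\in\operatorname{im}u$ and $\theta_0$ with $y\notin\rho_{\theta_0}(\operatorname{im}u)$.

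Let $\beta=b\,\hat\Omega$, where $b\ge0$ is a bump function at $y$ that vanishes on $\rho_{\theta_0}(\operatorname{im}u)$. The real function

$$
\theta\longmapsto\int u^*\rho_\theta^*\beta
$$

is positive at $0$ and zero at $\theta_0$. So it has a nonzero Fourier coefficient of some index $q\ge1$. The form

$$
\alpha=\int_0^1e^{-2\pi iq\theta}\rho_\theta^*\beta\,d\theta
$$

then has weight $q$ in the sense of (a), and $\int u^*\alpha\ne0$.

By (F1), the pairs $(t,u)$ just considered form a compact space on which these integrals are continuous. So finitely many such forms give $|\Phi|>2\kappa$ on that space, for some $\kappa>0$. Append zero forms of weight $1$, if necessary, to arrange $D>d$. A second application of (F1) gives (b) for nearby $J'$ and $p'$.

**Step 3. A compact one-manifold.** Put $m=D-d-1$. Let the circle act by scalar multiplication on the unit sphere $S\subset\mathbb C^{m+1}$, and with weights $q_1,\dots,q_D$ on $\mathbb C^D$. By (a), $\Phi$ is equivariant. Choose:

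- $\hat\Omega$-tame structures $J_{t,\tau}$ close to $\hat J_t$, for $(t,\tau)\in[0,1]\times S$, with $J_{0,\tau}=\hat J_0$ and $J_{t,e^{2\pi i\theta}\tau}=(\rho_\theta)_*J_{t,\tau}$;
- a point $p'$ close to $p$;
- a smooth equivariant map $\eta:[0,1]\times S\to\mathbb C^D$ with $|\eta|<\kappa$.

Let $\mathcal N$ be the set of circle orbits of triples $(t,\tau,u)$, where $u$ is a $J_{t,\tau}$-stable sphere of class $A$ in $X$ with one marked point $z_0$, and

$$
\pi(u(z_0))=p',\qquad \Phi(u)=\eta(t,\tau).\tag{1}
$$

By (F1), $\mathcal N$ is compact. By (b), none of its curves meets $\partial X$. If the choices are close enough to $\hat J_t$ and $p$, then $\mathcal N$ has no point with $t=1$. Otherwise (F1) and projection to $V$ would give a $J_1$-stable sphere of class $A$ through $p$.

At $t=0$, the projection of $u$ to $M$ is holomorphic of area zero, hence constant. Its projection to $S^2$ has degree one. So $u$ is a holomorphic section of $L$ over a sphere $\mathrm{pt}\times S^2$. Such curves are regular: the linearized operator is triangular, and its diagonal terms are Cauchy–Riemann operators on line bundles of degrees $d,2,0,\dots,0$. Moreover, $u\mapsto\pi(u(z_0))$ is a submersion on the space of these curves.

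For $t>0$ we make generic choices. The circle acts freely on $S$, so over a local slice of $S\to\mathbb{CP}^m$ the equivariance conditions impose no restriction. Thus (F3) applies to the spaces of circle orbits, with parameter space $(0,1]\times\mathbb{CP}^m$.

By Sard's theorem, we may next choose $p'$ and then $\eta$ so that the equations

$$
\pi(u'(z_0))=p',\qquad \sum m_j\Phi(u_j')=\eta(t,\tau)\tag{2}
$$

are transverse on each moduli space of simple stable spheres $u'$ in $\operatorname{Int}X$, for each choice of positive integers $m_j$. These are countably many conditions. We also require (1) to be transverse at $t=0$.

For $k$ nodes and total class $B$, the solutions of (2) form a manifold of dimension

$$
(2n+4)+2c_1(B)-4-2k+(2m+1)-(2n+2)-2D\;=\;1-2k-2\big(c_1(A)-c_1(B)\big).
$$

Now take a point of $\mathcal N$ with $t>0$. By (F2), its underlying simple sphere $u'$ solves (2). By Step 1,

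$$
c_1(B)=\sum c_1(u_j')\le\sum m_jc_1(u_j')=c_1(A).
$$

The dimension above cannot be negative, so $k=0$. Then $A=m_1B$, and $m_1=1$ because $A$ has degree one over $S^2$. So $u$ has exactly one nonconstant component, and that component is simple. With only one marked point, stability leaves no room for constant components.

Thus $\mathcal N$ consists of simple smooth spheres cut out transversely. It is a compact oriented one-manifold whose boundary is its part over $t=0$. The signed count of this boundary is therefore zero.

**Step 4. The count at $t=0$.** Let $\mathcal H\cong\mathbb C^{d+1}$ be the space of holomorphic sections of $L$ over the sphere $\mathrm{pt}\times S^2$ through $p'$, with norm $\|\xi\|=\max r(\xi)$. The boundary of $\mathcal N$ is the zero set of $\Phi(\xi)-\eta(0,\tau)$ on

$$
\big(\{\|\xi\|<1\}\times S\big)/S^1.
$$

This manifold is connected, so the orientation used in Step 3 agrees with the complex one up to an overall sign. It is an open subset of $\Sigma/S^1\cong\mathbb{CP}^{D}$, where

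$$
\Sigma=\{(\xi,\tau)\in\mathcal H\oplus\mathbb C^{m+1}:\max(\|\xi\|,|\tau|)=1\}.
$$

The map

$$
(\xi,\tau)\longmapsto\Phi(\xi)-|\tau|\,\eta(0,\tau/|\tau|),
$$

with the last term read as $0$ at $\tau=0$, is continuous and equivariant on $\Sigma$. It therefore defines a section of $\mathcal O(q_1)\oplus\dots\oplus\mathcal O(q_D)$ over $\mathbb{CP}^D$. By (b), it has no zero with $\|\xi\|=1$, so its zeros are exactly the boundary points of $\mathcal N$.

Their signed count is, up to sign, the Euler number $q_1\cdots q_D\ne0$. This contradicts Step 3. $\square$

### 4.2 Proof of Theorem 1.4

Let $g$ embed $B^{2n+2}(c)$ in the interior of $M\times B^2(\lambda)$. Its image is compact, so by admissibility we may assume that $M$ is geometrically bounded, with structure $J$. Embed $B^2(\lambda)$ in a sphere $S^2$ of area $\lambda'>\lambda$. Choose a compact $K\subset M$ such that the image of $g$ lies in the interior of $K\times S^2$.

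The space of tame complex structures on a symplectic vector space is contractible. So there is a path $J_t$ of tame structures on $M\times S^2$, starting at $J_0=J\oplus i$ and equal to $J_0$ outside $K\times S^2$, such that $g^*J_1$ is standard. Put $p=g(0)$.

We check the hypothesis of Proposition 4.1. If $M$ is closed there is nothing to check. In general, the monotonicity lemma [S, Proposition 4.3.1] provides constants $r_0,a_0>0$ such that any nonconstant $J$-curve that is proper in a metric ball of radius $r_0$, and passes through its centre, has area at least $a_0$.

A $J_t$-stable sphere of class $A$ through $p$ projects to a connected curve in $M$ that meets $K$. Outside $K$, this curve is $J$-holomorphic and has area at most $\lambda'$. It can therefore pass through the centres of at most $\lambda'/a_0$ disjoint balls of radius $r_0$ lying outside $K$. So it stays within a fixed distance of $K$, and hence in a fixed compact set, by completeness.

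Proposition 4.1 now gives a $J_1$-stable sphere of area $\lambda'$ through $g(0)$. Pull back by $g$ a nonconstant component through this point. The result is a proper holomorphic curve through the centre of the standard open ball of capacity $c$. By the classical monotonicity formula, its area is at least $c$. Hence $c\le\lambda'$, and we let $\lambda'\to\lambda$. $\square$

**Remark 4.2.** On an arbitrary manifold, monotonicity still holds near each compact set $K\subset\operatorname{Int}M$, with constants depending on $K$. The same proof then gives $c(K\times B^2(\lambda))\le\lambda$ for all $\lambda$ below some $\lambda_0(K)>0$. Corollary 1.2 shows that $\lambda_0(K)$ cannot always be chosen independently of $K$.
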